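\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fu}{\mathfrak u}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
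\newcommand{\vol}{\operatorname{vol}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}

\title[Types in generalized Whittaker modules]{Types and multiplicities in generalized Whittaker modules of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 20G25, 17B08}
\keywords{Generalized Whittaker modules, wave-front sets, Slodowy slices, orbit method, branching laws}

\begin{document}

\begin{abstract}
Let $\pi$ be an admissible representation of finite length of a reductive group over a finite extension of $\mathbb Q_p$, or of a finite central cover. For linear groups, Deng proved that the generalized Whittaker module $\pi_f$ is nonzero exactly when $f$ lies in the wave-front set of $\pi$. We determine how $\pi_f$ decomposes under every sufficiently small uniform subgroup of the reductive centralizer of $f$. A type occurs if and only if some point of the wave-front set on the Slodowy slice lies over its coadjoint orbit. Its multiplicity is finite if and only if these points form a compact set, and is then given by symplectic volumes. The trivial subgroup gives the theorems of Deng and of M{\oe}glin and Waldspurger for neutral models.

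We deduce necessary and sufficient conditions for $\pi_f$ to be admissible, or admissible of finite length, and in the second case we compute its whole local character expansion. We also find all generalized Whittaker models of its restriction to any connected reductive subgroup. The residue characteristic is arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Background and main results}

Let $F$ be a finite extension of $\mathbb Q_p$ with a nontrivial additive character $\psi$. Let $G$ be the group of $F$-points of a connected reductive group, and let $B$ be a nondegenerate invariant symmetric form on its Lie algebra $\g$. Orbits are $G$-orbits, and closures refer to the analytic topology. Let $\wt G$ be a topological central extension of $G$ by a finite group; the case $\wt G=G$ is included.

Throughout, $\pi$ is an admissible complex representation of $\wt G$ of finite length. Its local character expansion has a coefficient $c_\OO(\pi)$ for each nilpotent orbit $\OO$. The wave-front set $\WF(\pi)$ is the closure of the union of the orbits with $c_\OO(\pi)\neq0$.

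Fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\g$, possibly zero. Let $M\subset G$ be its centralizer, with Lie algebra $\fm$. The generalized Whittaker module $\pi_f$ is a smooth representation of a finite cover $\wt M$ of $M$, and its linear dual is the space of neutral Whittaker functionals (Section~\ref{subsec:module}). For $f=0$ we have $M=G$ and $\pi_f=\pi$.

M{\oe}glin and Waldspurger \cite{MW} proved that $\dim\pi_f=c_{Gf}(\pi)$ when $Gf$ is a maximal orbit of $\WF(\pi)$. Varma \cite{Var} treated $p=2$, and Patel \cite{Pat} treated covers. For $\wt G=G$, Deng \cite[Theorem~1.1]{Deng} recently proved
\begin{equation}\label{eq:Deng}
 \pi_f\neq0\quad\Longleftrightarrow\quad f\in\WF(\pi),
\end{equation}
which G\'omez, Gourevitch and Sahi had established for $\GL_n$ \cite[Theorem~E]{GGS17}. We refine \eqref{eq:Deng} to a statement about each type of $\pi_f$, with its multiplicity.

The answer is expressed on the Slodowy slice $S_f=f+\g^e$. Put
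\[
 \XX=\WF(\pi)\cap S_f .
\]
For each nilpotent orbit $\OO$, the intersection $\OO\cap S_f$ is a symplectic manifold. We write $\mu_{\OO,f}$ for its Liouville measure, viewed as a measure on $S_f$.

A finitely generated $\mathbb Z_p$-submodule $\Delta\subset\g$ is \emph{uniform} if $[\Delta,\Delta]\subset2p\Delta$. It need not span $\g$. Write $\Delta^\perp$ for its annihilator under $\psi\circ B$. For small uniform $\Delta$, a \emph{$\Delta$-cell} is a subset of $\g$ of the form
\[
 \Omega=\Ad(\exp\Delta)\xi+(2\Delta)^\perp .
\]
The orbit method splits every smooth representation $V$ of $\exp\Delta$ as $V=\bigoplus_\Omega V[\Omega]$. For odd $p$, the cells correspond to the coadjoint orbits of $\exp\Delta$, and $V[\Omega]$ is the isotypic component of the irreducible representation attached to $\Omega$. For $p=2$ it is a finite sum of isotypic components.

\begin{theorem}\label{thm:main}
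There is a lattice $\Lambda_M\subset\fm$ such that the following statements hold for every uniform $\Delta\subset\Lambda_M$ and every $\Delta$-cell $\Omega$.
\begin{enumerate}
\item $\pi_f[\Omega]\neq0$ if and only if $\Omega\cap\XX\neq\varnothing$.
\item $\pi_f[\Omega]$ is finite-dimensional if and only if $\Omega\cap\XX$ is compact. In that case
\[
 \dim\pi_f[\Omega]=\sum_{c_\OO(\pi)\neq0}c_\OO(\pi)\,\mu_{\OO,f}(\Omega\cap S_f).
\]
\end{enumerate}
\end{theorem}

For $\Delta=0$ the only cell is $\g$. Part (1) is then \eqref{eq:Deng}. Part (2) gives the formula of M{\oe}glin and Waldspurger, and shows that $\pi_f$ is infinite-dimensional at every non-maximal orbit of $\WF(\pi)$. For $f=0$, part (1) says that the types of $\pi$ on a small subgroup are exactly those whose coadjoint orbits meet the wave-front set. No type is excluded: one lattice $\Lambda_M$ serves for all $\Delta$ and all $\Omega$.

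Now let $H\subset M$ be the group of $F$-points of an algebraic subgroup, with Lie algebra $\fh$ and preimage $\wt H$ in $\wt M$. Define
\[
 r_H:\g\longrightarrow\fh^*,\qquad r_H(\xi)=B(\xi,\cdot)|_\fh .
\]
When $H$ is reductive, we identify $\fh^*$ with $\fh$ by an invariant form.

\begin{theorem}\label{thm:adm}
\begin{enumerate}
\item The representation $\pi_f|_{\wt H}$ is admissible if and only if $\XX\cap\fh^\perp\subset\{f\}$.
\item Let $H$ be connected reductive. Then $\pi_f|_{\wt H}$ is admissible of finite length if and only if $\XX\cap\fh^\perp\subset\{f\}$ and $r_H(\XX)$ consists of nilpotent elements. In that case $\WF(\pi_f|_{\wt H})=r_H(\XX)$, and for every nilpotent $H$-orbit $\OO'=Hf'$,
\begin{equation}\label{eq:coeff}
 c_{\OO'}(\pi_f|_{\wt H})=\sum_\OO c_\OO(\pi)\cdot\#\{s\in\OO\cap S_f:r_H(s)=f'\}.
\end{equation}
The sum runs over the orbits $\OO\subset\WF(\pi)$ with $\dim\OO=\dim Gf+\dim\OO'$.
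\end{enumerate}
\end{theorem}

The next result extends \eqref{eq:Deng} to restrictions, which in general are neither admissible nor of finite length.

\begin{theorem}\label{thm:branch}
Let $H\subset M$ be connected reductive and let $f'\in\fh^*$ be nilpotent. The following are equivalent:
\begin{enumerate}
\item $(\pi_f|_{\wt H})_{f'}\neq0$;
\item $\tau_{f'}\neq0$ for some irreducible subquotient $\tau$ of $\pi_f|_{\wt H}$;
\item $f'\in\overline{r_H(\XX)}$.
\end{enumerate}
\end{theorem}

Corollary~\ref{cor:unip} gives a version for arbitrary characters of arbitrary unipotent subgroups.

\subsection{The argument}

Let $\nu=\sum c_\OO(\pi)\mu_\OO$ be the measure whose Fourier transform is the character of $\pi$ near the identity, and put $\nu_f=\sum c_\OO(\pi)\mu_{\OO,f}$. We exhaust $\pi_f$ by finite-dimensional subspaces $\pi_{f,n}$ and $S_f$ by compact boxes $D_n$. A small subgroup of $\wt M$ acts on $\pi_{f,n}$, and we show that its character is exactly the Fourier transform of $\nu_f|_{D_n}$. In particular
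\[
 \dim\pi_{f,n}[\Omega]=\nu_f(D_n\cap\Omega).
\]

The coefficients of non-maximal orbits can be negative, so the right side might vanish by cancellation. The main step is to exclude this. Theorem~\ref{thm:pos} provides a single lattice $P$ such that
\[
 \nu(\xi+P)>0\qquad\text{for every }\xi\in\WF(\pi).
\]
For $\xi$ in a fixed compact set, such a lattice is easy to find. The difficulty is that $\xi$ may go to infinity while its direction approaches a smaller orbit. We then conjugate $\xi$ so as to decrease its size. On a suitable slice this replaces one box by a smaller one, with no loss in $P$. We continue until $\xi$ is bounded or its direction has moved to a larger orbit. The lattice must be enlarged only when the orbit changes, and this happens a bounded number of times.

\subsection{Comparison with the nonvanishing theorem}

Deng isolates one maximal orbit by taking $t^{-2}s$, with $s$ fixed on that orbit and $t$ small. How small $t$ must be depends on $s$. This suffices for \eqref{eq:Deng}, but it cannot reach all cells, and many cells meet several orbits. From \cite{Deng} we take the use of the idempotents of Boyarchenko and Sabitova \cite{BS}, and the matrix estimate in Lemma~\ref{lem:intertwine}. We do not use \eqref{eq:Deng} itself.

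Our results describe $\pi_f$ near the identity of $\wt M$, and only for neutral models. The wave-front set cannot control all degenerate models: the Steinberg and supercuspidal representations of $\GL_2(F)$ have the same wave-front set, but only the former has a nonzero Jacquet module. We do not prove the conjecture of Liu and Prasad \cite[Conjecture~1.1]{LP}, which involves Jacquet modules in this way.

\subsection{Relation to other work}

Approximating Whittaker quotients by eigenspaces of compact groups is the method of Rodier \cite{Rod} and of \cite{MW}; see \cite[Section~2]{OT} for a recent version at the regular orbit. The action of the centralizer is used in \cite{JLS,GGS21} to constrain maximal orbits. The induction in Theorem~\ref{thm:pos} is modelled on the descent and recovery arguments of Waldspurger and DeBacker \cite{DeB}. We replace the building by finitely many rational slices, which avoids any hypothesis on $p$. The descent in Section~\ref{subsec:length} follows an idea of Howe \cite{How74}.

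The asymptotic relation between types and wave-front sets of $p$-adic groups is studied in \cite{Hei,Prz}. Restrictions to small compact open subgroups are described through nilpotent orbits by Nevins \cite{Nev} for $\operatorname{SL}_2$ and by Henniart and Vign\'eras \cite{HV} for $\GL_n(D)$. For $f=0$, Theorem~\ref{thm:adm}(1) resembles Kobayashi's criterion for real groups \cite{Kob}. Over $\mathbb C$, Ginzburg \cite{Gin} and Losev \cite{Los} showed that Whittaker reduction restricts associated varieties to the slice.

\subsection{Organization}

Section~\ref{sec:setup} fixes conventions and recalls the orbit method. Section~\ref{sec:slice} compares orbital measures with measures on the slice, and Section~\ref{sec:pos} proves strict positivity. Section~\ref{sec:filtration} constructs the spaces $\pi_{f,n}$ and computes their characters. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:restriction} derives the other results.

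\section{Idempotents, character expansions and Whittaker modules}\label{sec:setup}

\subsection{Lattices and the exponential map}

Let $\fo$ be the ring of integers of $F$, let $\varpi$ be a uniformizer, and put $q=|\varpi|^{-1}$. Only $\psi\circ B$ matters, so we rescale and assume that $\psi$ is trivial on $\fo$ but not on $\varpi^{-1}\fo$. A \emph{lattice} in an $F$-space is a compact open $\fo$-submodule. It defines a norm, of which it is the unit ball.

For uniform $\Delta$, the Campbell--Hausdorff series defines a group $\exp\Delta$ whose Haar measure is the additive one \cite[Section~2.1]{BS}. Fix a faithful matrix representation of $G$, and let $m$ be the order of the kernel of $\wt G\to G$. Choose a lattice $\Lambda_0\subset\g$ such that $m^{-1}\Lambda_0$ is uniform, the matrix exponential converges on it, and $\wt G$ splits over $\exp(m^{-1}\Lambda_0)$. For $Y\in\Ad(G)\Lambda_0$, define $\exp Y\in\wt G$ as the $m$-th power of any lift of $\exp(Y/m)$. This map commutes with conjugation and agrees with the splitting on $\Lambda_0$.

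Thus $\exp\Delta$ is a subgroup of $\wt G$ whenever $\Delta$ is uniform and conjugate into $\Lambda_0$. All uniform modules below are of this kind. Every unipotent subgroup of $G$ is contracted by a cocharacter, so the same map lifts it to $\wt G$.

For a measure $\phi$ on $\exp\Delta$, put
\[
 \widehat\phi(\xi)=\int\psi\bigl(-B(\xi,\log g)\bigr)\,d\phi(g)\qquad(\xi\in\g).
\]

\subsection{Central idempotents}

Let $\Delta$ be uniform. The group $\g/(2\Delta)^\perp$ is the Pontryagin dual of $2\Delta$, and a cell is a finite union of cosets of $(2\Delta)^\perp$. Hence there is a unique measure $\epsilon_\Omega$ on $\exp(2\Delta)$ with $\widehat{\epsilon_\Omega}=\one_\Omega$. It is invariant under conjugation by $\exp\Delta$.

We use the following result of \cite[Theorem~2.6 and its proof, Proposition~2.7(b)]{BS}; for odd $p$ the orbit method goes back to Howe \cite{How77}. If $\phi,\phi'$ are locally constant densities on $\exp(2\Delta)$, invariant under conjugation by $\exp\Delta$, then
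\begin{equation}\label{eq:BS}
 \widehat{\phi*\phi'}=\widehat\phi\;\widehat{\phi'} .
\end{equation}
So the $\epsilon_\Omega$ are pairwise orthogonal central idempotents. For a smooth representation $V$ of $\exp\Delta$, put $V[\Omega]=\epsilon_\Omega V$. Let $\Spec_\Delta(V)$ be the union of the cells with $V[\Omega]\neq0$.

\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item $V=\bigoplus_\Omega V[\Omega]$, and $V$ is admissible if and only if every $V[\Omega]$ is finite-dimensional.
\item Let $\epsilon$ be an idempotent measure on $\exp(2\Delta)$ with $\widehat\epsilon=\one_A$. Then $\epsilon V\neq0$ if and only if $A$ meets $\Spec_\Delta(V)$.
\item If $\Delta'\subset\Delta$ is uniform, then $\Spec_{\Delta'}(V)=\Spec_\Delta(V)+(2\Delta')^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
The finite sum of the $\epsilon_\Omega$ with $\Omega\subset(2p^j\Delta)^\perp$ is the Haar probability measure of $\exp(2p^j\Delta)$. This gives (1).

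For (2) we may assume that $V$ is irreducible, so that $V=V[\Omega]$ for one cell $\Omega$. Expand the function $Y\mapsto\Tr(\exp Y\mid V)$ on $2\Delta$ in additive characters. The coefficients are constant on cells. Testing against the idempotents $\epsilon_{\Omega'}$ shows that they vanish outside $\Omega$. Therefore
\[
 \dim\epsilon V=\Tr(\epsilon\mid V)=\dim V\cdot\frac{|\Omega\cap A|}{|\Omega|},
\]
where $|\cdot|$ counts cosets of $(2\Delta)^\perp$. This proves (2). Applying (2) to the idempotents of the $\Delta'$-cells gives (3).
\end{proof}

\subsection{The local character expansion}

There are finitely many nilpotent orbits. Each is a locally closed submanifold, is stable under multiplication by nonzero squares, and has only orbits of smaller dimension in its boundary; see \cite{McN} and \cite[Section~2.3]{Deng}. For $\xi,X,Y\in\g$ put
\[
 \omega_\xi(X,Y)=B(\xi,[X,Y]).
\]
This defines the symplectic form on the orbit of $\xi$. The \emph{Liouville measure} of a symplectic manifold is the one that is self-dual for $\psi\circ\omega$ on each tangent space. Let $\mu_\OO$ be the Liouville measure of $\OO$, as in \cite{MW}. It is finite on compact subsets of $\g$ \cite{Rao}, and
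\[
 \mu_\OO(t^2A)=|t|^{\dim\OO}\mu_\OO(A).
\]

The local character expansion is due to Harish-Chandra \cite[Theorem~16.2]{HC}, and to Li \cite[Section~4]{Li} for covers. It passes to finite length by additivity. It states that there are a uniform lattice $\Lambda_\pi\subset\Lambda_0$ and unique coefficients $c_\OO(\pi)$ such that
\begin{equation}\label{eq:LCE}
 \Tr\pi(\phi)=\int_\g\widehat\phi\,d\nu,\qquad \nu=\sum_\OO c_\OO(\pi)\mu_\OO,
\end{equation}
for every locally constant density $\phi$ on $\exp\Lambda_\pi$.

\begin{lemma}\label{lem:nonneg}
Put $P_0=(2\Lambda_\pi)^\perp$. Then $\nu(\xi+P)\geq0$ for every $\xi\in\g$ and every lattice $P\supset P_0$.
\end{lemma}

\begin{proof}
The $\Lambda_\pi$-cell $\Omega$ containing $\xi$ is a finite disjoint union of conjugates of $\xi+P_0$, and $\nu(\Omega)=\dim\pi[\Omega]$ by \eqref{eq:LCE}. Since $\nu$ is invariant, $\nu(\xi+P_0)\geq0$. A coset of $P$ is a finite union of cosets of $P_0$.
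\end{proof}

\subsection{The Whittaker module}\label{subsec:module}

Let $\g=\bigoplus\g_j$ be the grading by $\ad h$, so that $f\in\g_{-2}$. Let $\gamma$ be the cocharacter attached to $h$; it acts on $\g_j$ by $t^j$. Put $N=\exp\g_{\geq1}$ and $N_2=\exp\g_{\geq2}$. Choose complementary Lagrangians $\ell,\ell'$ in $(\g_1,\omega_f)$. The formula
\[
 \theta(\exp Y)=\psi(-B(f,Y))
\]
defines a character of $L_f=\exp(\ell\oplus\g_{\geq2})$.

Let $\sigma$ be the irreducible smooth representation of $N$ on which $N_2$ acts by $\theta$. It is realized on $C_c^\infty(\ell')$ and carries the Weil representation of the metaplectic cover of $\operatorname{Sp}(\g_1)$. Let $\wt M$ be the fibre product over $M$ of the pullbacks of this cover and of $\wt G$. For a smooth representation $V$ of $\wt G$, the Stone--von Neumann theorem \cite[Chapter~2]{MVW} gives a decomposition of the twisted coinvariants:
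\begin{equation}\label{eq:module}
 V_{N_2,\theta}=\sigma\otimes V_f,\qquad V_f=\Hom_N(\sigma,V_{N_2,\theta}).
\end{equation}
The group $\wt M$ acts smoothly on $V_f$, and \eqref{eq:module} is equivariant. The functor $V\mapsto V_f$ is exact. Since $\sigma_{L_f,\theta}$ is a line, $\Hom_{L_f}(V,\theta)$ is the dual of $V_f$. Near zero in $\fm$, the exponential map lifts to $\wt M$, compatibly with its lift to $\wt G$.

\section{Orbital measures on a rational Slodowy slice}\label{sec:slice}

\subsection{A graded lattice}

Put $\fc=[e,\g]$. By $\mathfrak{sl}_2$-theory,
\[
 \g=\fc\oplus\g^f=[f,\g]\oplus\g^e,\qquad \g_{\geq1}\subset\fc,\qquad\g^e\subset\g_{\geq0}.
\]
The $B$-orthogonals of $\fc$ and $\g^f$ are $\g^e$ and $[f,\g]$. The form $\omega_f$ has radical $\g^f$, and
\[
 \fc^+=\ell\oplus\g_{\geq2},\qquad\fc^-=\ell'\oplus(\fc\cap\g_{\leq0})
\]
are complementary Lagrangians of $\fc$. Let $dX$ be the Liouville measure of $(\fc,\omega_f)$.

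Choose graded lattices $\Gamma^+\subset\fc^+$ and $\Gamma^0\subset\g^f$, and put
\[
 \Gamma^-=\{Y\in\fc^-:\omega_f(\Gamma^+,Y)\subset2\fo\},\quad
 \Gamma_\fc=\Gamma^+\oplus\Gamma^-,\quad
 \Gamma=\Gamma_\fc\oplus\Gamma^0,\quad R=\Gamma^\perp .
\]
The dual of $\Gamma_\fc$ for $\omega_f$ is $\frac12\Gamma_\fc$. Consequently, with $R^e=R\cap\g^e$,
\begin{equation}\label{eq:R}
 R=[\tfrac12\Gamma_\fc,f]\oplus R^e,\qquad
 \delta:=\vol(\tfrac12\Gamma_\fc)=[\tfrac12\Gamma^+:\Gamma^+]=|2|^{-\dim\fc/2}.
\end{equation}

Put $\gamma_n=\gamma(\varpi^{-n})$ and $\kappa=\varpi^{-2}\Ad(\gamma_1)$. The map $\kappa$ acts on $\g_j$ by $\varpi^{-j-2}$. It preserves every nilpotent orbit, it fixes $f$, and $\kappa^{-n}s\to f$ as $n\to\infty$ for every $s\in S_f$. Let $d$ be the largest weight of $\ad h$. For $n,k\in\mathbb Z$ define
\[
 R_{n,k}=\varpi^{-k}\Ad(\gamma_n)R,\qquad
 C_{n,k}=\tfrac12\varpi^{2n-k}\Ad(\gamma_n)\Gamma_\fc,
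\]
\begin{equation}\label{eq:Re}
 R^e_{n,k}=R_{n,k}\cap\g^e=\bigoplus_{j=0}^d\varpi^{-k-nj}(R^e\cap\g_j).
\end{equation}

\subsection{A product formula}

The first assertion of the next lemma is standard \cite{GG}.

\begin{lemma}\label{lem:slice}
Each nilpotent orbit $\OO$ meets $S_f$ transversally in a symplectic manifold of dimension $\dim\OO-\dim\fc$, possibly empty. Moreover, there is an integer $a$ with the following properties. Put $\Sigma_n=f+R^e_{n,2n-a}$.
\begin{enumerate}
\item If $k\leq2n-a$ and $s\in\Sigma_n$, then $\Phi(X,y)=\Ad(\exp X)y$ is a bijection
\[
 C_{n,k}\times(s+R^e_{n,k})\longrightarrow s+R_{n,k}.
\]
It carries $dX\times\mu_{\OO,f}$ to $\mu_\OO$ for every $\OO$.
\item $\Ad(\exp X)R=R$ for $X\in C_{0,-a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\g=[\fc,s]\oplus\g^e$ for $s\in S_f$ near $f$, and hence for all $s\in S_f$ by applying powers of $\kappa$. This gives transversality and, for $s\in\OO\cap S_f$,
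\[
 T_s\OO=[\fc,s]\oplus T_s(\OO\cap S_f).
\]
If $X\in\fc$ and $[Y,s]\in\g^e$, then $\omega_s(X,Y)=B(X,[Y,s])=0$. The two summands are therefore orthogonal, and both are symplectic.

We prove (1) first for $n=0$. The differential of $\Phi$ at $(0,f)$ is $(X,Z)\mapsto[X,f]+Z$. By \eqref{eq:R}, it is an isometry for the norms of $\frac12\Gamma_\fc\oplus R^e$ and $R$. By the inverse function theorem, for large $a$ the map $\Phi$ is an isometry of $C_{0,-a}\times\Sigma_0$ onto $f+\varpi^aR$. It therefore maps balls onto balls, which gives the bijection.

The differential of $\Phi$ at $(X,y)$, followed by $\Ad(\exp(-X))$, is the identity on $\g^e$. Modulo $\g^e$, it sends $Y\in\fc$ to $[A_{X,y}Y,y]$, where $A_{X,y}\in\operatorname{End}(\fc)$ is continuous in $(X,y)$ and $A_{0,f}=1$. By the orthogonal decomposition above, the Jacobian with respect to $dX\times\mu_{\OO,f}$ and $\mu_\OO$ is
\[
 |\det A_{X,y}|\cdot\bigl|\operatorname{Pf}(\omega_y|_\fc)/\operatorname{Pf}(\omega_f|_\fc)\bigr| .
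\]
This does not depend on $\OO$, and it equals $1$ near $(0,f)$. Increasing $a$, we obtain (1) for $n=0$, and also (2).

For general $n$, use $\kappa^n\Phi(X,y)=\Phi(\Ad(\gamma_n)X,\kappa^ny)$. The map $\Ad(\gamma_n)$ on $\fc$ and the map $\kappa^n$ on $\OO$ and on $\OO\cap S_f$ all multiply the symplectic form by $\varpi^{-2n}$. So the identity of measures is preserved.
\end{proof}

In particular, $\mu_{\OO,f}$ is finite on compact subsets of $S_f$. With $\nu_f=\sum c_\OO(\pi)\mu_{\OO,f}$, the invariance of $\nu$ gives
\begin{equation}\label{eq:product}
 \nu\bigl(\Ad(\gamma_n^{-1})s+\varpi^{-k}R\bigr)=\vol(C_{n,k})\,\nu_f(s+R^e_{n,k})
 \qquad(s\in\Sigma_n,\ k\leq2n-a).
\end{equation}

The sets $\Sigma_n=\kappa^n\Sigma_0$ increase with $n$. Their union is $S_f$ and their intersection is $\{f\}$. The lemma and the contraction show that $\OO$ meets $S_f$ if and only if $f\in\overline\OO$, as in \cite[Lemma~4.1]{Deng}. The manifold $Gf\cap S_f$ is discrete and stable under $\kappa^{-1}$, so it equals $\{f\}$. Hence every other nilpotent point of $S_f$ lies in an orbit of dimension greater than $\dim Gf$.

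\section{Strict positivity on the wave-front set}\label{sec:pos}

Write $W=\WF(\pi)$ in this section.

\begin{theorem}\label{thm:pos}
There is a lattice $P\supset P_0$ such that $\nu(\xi+P)>0$ for every $\xi\in W$.
\end{theorem}

Call a lattice $P\supset P_0$ \emph{positive on} a set $A\subset\g$ if $\nu(\xi+P)>0$ for all $\xi\in A\cap W$. By Lemma~\ref{lem:nonneg}, every larger lattice is then positive on $A$ as well.

\begin{lemma}\label{lem:bounded}
Let $P$ be a lattice and let $A$ be compact. For all large $n$, the lattice $\varpi^{-2n}P$ is positive on $\varpi^{-2n}A$.
\end{lemma}

\begin{proof}
It suffices to treat a single coset $A=x+P$ that meets $W$. Among the orbits that meet $A$ and have nonzero coefficient, choose $\OO$ of largest dimension, and take $y\in\OO\cap A$. No other orbit with nonzero coefficient has $y$ in its closure, since it would meet $A$ and have larger dimension. Choose a lattice $P'\subset P$ such that $y+P'$ meets none of these other orbits. Then
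\[
 \nu\bigl(\varpi^{-2n}(y+P')\bigr)=c_\OO(\pi)\,q^{n\dim\OO}\mu_\OO(y+P')\neq0 .
\]
When $\varpi^{-2n}P'\supset P_0$, all cosets of $\varpi^{-2n}P'$ have nonnegative measure. The set $\varpi^{-2n}A$ is a union of such cosets, and one of them has nonzero measure.
\end{proof}

For $A\subset\g$ put $A^+=\bigcup_{n\in\mathbb Z}\varpi^{2n}A$.

\begin{proposition}\label{prop:local}
Every nonzero point of $W$ has a neighborhood $A$ such that some lattice is positive on $A^+$.
\end{proposition}

\begin{proof}
We use descending induction on the dimension of the orbit of the point. In this proof, call the point $f$, complete it to a triple, and use the notation of Section~\ref{sec:slice} for that triple.

The set $T=W\cap(\Sigma_0\smallsetminus\Sigma_{-1})$ is compact, and its points lie in orbits of dimension greater than $\dim Gf$. By the induction hypothesis and compactness, some lattice is positive on $T^+$.

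Put $c=a+d+2$. The set $A_0=\varpi^{-c}\fo\cdot\Sigma_0$ is compact. By Lemma~\ref{lem:bounded}, we can choose an even integer $k$ such that
\[
 P=\varpi^{-k}R\quad\text{is positive on }T^+\text{ and on }\varpi^{-k}A_0 .
\]
We show, by induction on $n$, that this same $P$ is positive on $\varpi^{-2n}\Sigma_0$ for every $n$.

If $2n\leq k+c$, then $\varpi^{-2n}\Sigma_0\subset\varpi^{-k}A_0$, and the claim holds. Let $2n>k+c$ and $s\in W\cap\Sigma_0$. The claim holds if $s\in T$, so assume $s\in\Sigma_{-1}$. Put $x=\kappa^ns\in\Sigma_{n-1}$. Then
\[
 \Ad(\gamma_n^{-1})x=\varpi^{-2n}s,\qquad
 \Ad(\gamma_{n-1}^{-1})x=\varpi^{-2(n-1)}\kappa s,\qquad \kappa s\in W\cap\Sigma_0 .
\]
Since $k\leq2(n-1)-a$, formula \eqref{eq:product} applies at the indices $n-1$ and $n$. At the index $n-1$, it shows with Lemma~\ref{lem:nonneg} that
\[
 \nu_f(y+R^e_{n-1,k})\geq0\qquad\text{for all }y\in\Sigma_{n-1}.
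\]
By the induction on $n$, this inequality is strict for $y=x$. From \eqref{eq:Re} and $2n>k+a+d+2$ we get
\[
 R^e_{n-1,k}\subset R^e_{n,k}\subset R^e_{n-1,\,2(n-1)-a}.
\]
Thus $x+R^e_{n,k}$ lies in $\Sigma_{n-1}$ and is a disjoint union of cosets of $R^e_{n-1,k}$, one of which contains $x$. Hence $\nu_f(x+R^e_{n,k})>0$. Formula \eqref{eq:product} at the index $n$ now gives $\nu(\varpi^{-2n}s+P)>0$, as claimed.

By Lemma~\ref{lem:slice}, every point of $A=f+\varpi^aR$ is conjugate to a point of $\Sigma_0$ by an element that preserves $P$. So $P$ is positive on $A^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Take any lattice $P_1\subset\g$. The set $T=W\cap(P_1\smallsetminus\varpi^2P_1)$ is compact, and $T^+=W\smallsetminus\{0\}$. By Proposition~\ref{prop:local}, some lattice is positive on $T^+$. By Lemma~\ref{lem:bounded}, some lattice is positive on $\{0\}$. Their sum is positive on $W$.
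\end{proof}

\section{A filtration of the Whittaker module and its character}\label{sec:filtration}

We return to the fixed triple. Until Section~\ref{subsec:trace}, $V$ is an arbitrary smooth representation of $\wt G$. The integer $n$ is always assumed larger than a bound that does not depend on $V$.

\subsection{Compact subgroups and intertwining}

Put
\[
 \fk_n=\varpi^n\Ad(\gamma_n)\Gamma=\bigoplus_j\varpi^{n(1-j)}(\Gamma\cap\g_j),\qquad
 K_n=\exp\fk_n,\qquad K_n'=\exp(\tfrac12\fk_n).
\]
Then $\fk_n^\perp=R_{n,n}$, and $\varpi^n\Ad(\gamma_n)$ preserves $\omega_f$. In particular $\omega_f(\fk_n,\fk_n)\subset2\fo$. Conjugating by $\gamma_n^{-1}$ shows that, for a constant $b$ independent of $n$ and all $X,Y\in\frac12\fk_n$,
\begin{equation}\label{eq:BCH}
\begin{gathered}
 {}[X,Y]\in\varpi^{n-b}\fk_n,\qquad B(f,\fk_n)\subset\varpi^{-n-b}\fo,\\
 \log(\exp X\exp Y)\equiv X+Y+\tfrac12[X,Y]\pmod{\varpi^{2n-b}\fk_n}.
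\end{gathered}
\end{equation}
Thus brackets of length at least three do not affect $\psi(B(f,\cdot))$. We obtain three facts.
\begin{itemize}
\item The formula $\chi(\exp Y)=\psi(-B(f,Y))$ defines a character of $K_n$.
\item The group $K_n'$ normalizes $K_n$ and fixes $\chi$.
\item The commutator of $\exp X,\exp Y\in K_n'$ lies in $K_n$, and $\chi$ takes the value $\psi(-\omega_f(X,Y))$ on it.
\end{itemize}
Let $V^{K_n,\chi}$ be the $\chi$-eigenspace, and let $\epsilon_n$ be the usual projector onto it. Put
\[
 U_n=\exp(\tfrac12\fk_n\cap\fc^+)\subset L_f,\qquad
 E_n=\{v\in V^{K_n,\chi}:uv=\theta(u)v\text{ for all }u\in U_n\}.
\]
For odd $p$ we have $K_n'=K_n$ and $E_n=V^{K_n,\chi}$.

The matrix estimate in the next proof is that of \cite[Lemma~4.2]{Deng}.

\begin{lemma}\label{lem:intertwine}
If $u\in N_2$ and $\epsilon_nu\epsilon_n\neq0$ on $V$, then $u\in U_n$.
\end{lemma}

\begin{proof}
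The character $\chi$ and its conjugate by $u$ agree on $\exp(\fk_n\cap\Ad(u)\fk_n)$. Hence $f-\Ad(u)f\in\fk_n^\perp+\Ad(u)\fk_n^\perp$, that is, $f+\fk_n^\perp$ meets its conjugate by $u$. Apply $\kappa^{-n}$ and put $u'=\gamma_n^{-1}u\gamma_n$. We obtain
\[
 \Ad(u')(f+x)=f+y\qquad\text{with }x,y\in\varpi^nR .
\]
In the matrix algebra, write $u'=1+A$. Then $A$ is a sum of terms of positive weight for $\ad h$, and
\[
 [A,f]=y-x+yA-Ax .
\]
The map $\ad f$ is injective on the sum of the positive weight spaces. Therefore $\|A\|\leq Cq^{-n}\max(1,\|A\|)$ for a constant $C$. For large $n$ this forces $\|A\|\leq Cq^{-n}$. Then $X=\log u'$ equals $A+O(q^{-2n})$, and
\[
 [X,f]=y-x+O(q^{-2n})\in\varpi^nR .
\]
Since $X\in\g_{\geq2}\subset\fc$, equation \eqref{eq:R} gives $X\in\frac12\varpi^n\Gamma_\fc$. Thus $\log u\in\frac12\fk_n\cap\g_{\geq2}$.
\end{proof}

\subsection{The filtration}

\begin{proposition}\label{prop:filtration}
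There is a uniform lattice $\Lambda\subset\fm$, independent of $V$, with the following property. The space $V_f$ is the increasing union of $\exp\Lambda$-stable subspaces $V_{f,n}$ such that
\[
 V^{K_n,\chi}\simeq V_{f,n}^{\oplus\delta}\qquad\text{as representations of }\exp\Lambda .
\]
\end{proposition}

\begin{proof}
The vectors of $\sigma=C_c^\infty(\ell')$ fixed by $\exp(\frac12\Gamma\cap\ell)$ and by $\exp(\Gamma\cap\ell')$ form a line. It is spanned by the indicator function $\varphi_0$ of $\Gamma\cap\ell'$. Since $\fk_n\cap\g_1=\Gamma\cap\g_1$, the natural map $V\to\sigma\otimes V_f$ of \eqref{eq:module} sends $E_n$ into $\varphi_0\otimes V_f$. Let $\varphi_0\otimes V_{f,n}$ be the image.

\emph{The map $E_n\to V_{f,n}$ is injective.} Suppose that $v\in E_n$ has image zero. Then $\int_U\theta(u)^{-1}uv\,du=0$ for some compact open subgroup $U\subset N_2$. Apply $\epsilon_n$. By Lemma~\ref{lem:intertwine}, only $u\in U\cap U_n$ contribute, and we get $\vol(U\cap U_n)\,v=0$.

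\emph{The images increase and exhaust $V_f$.} By the inverse function theorem, applied after conjugation by $\gamma_n^{-1}$, we have $K_n=K_n^+K_n^-$ with
\[
 K_n^+=\exp(\fk_n\cap\g_{\geq1}),\qquad K_n^-=\exp(\fk_n\cap\g_{\leq0}).
\]
The groups $K_n^-$ decrease to $\{1\}$, and $\chi$ is trivial on them. The groups $K_n^+$ and $U_n$ act on $\varphi_0\otimes V_f$ by $\chi$ and $\theta$. Indeed, each is generated by its intersections with $\exp\ell$, $\exp\ell'$ and $N_2$.

Let $v\in V$ be fixed by $K_n^-$ and have image $\varphi_0\otimes w$. Then $\epsilon_nv$ is the $\chi$-average of $v$ over $K_n^+$. Its $\theta$-average over $U_n$ lies in $E_n$ and still has image $\varphi_0\otimes w$. Hence $w\in V_{f,n}$. This applies to every $v\in E_{n-1}$. It also applies to any given lift of any $\varphi_0\otimes w$, once $n$ is large enough.

\emph{Equivariance.} Choose $\Lambda$ so small that every $g\in\exp\Lambda$ fixes $\varphi_0$ and satisfies $(\Ad(g)-1)\Gamma\subset4\Gamma$. Since $g$ centralizes $\gamma$ and $f$, it normalizes $K_n$ and fixes $\chi$. For $X\in\frac12\fk_n$, the element $X'=\Ad(g)X-X$ lies in $2\fk_n$ and satisfies
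\[
 B(f,X')=0,\qquad\tfrac12\omega_f(X,X')\in\fo .
\]
By \eqref{eq:BCH}, $\exp(-X)\exp(X+X')$ lies in the kernel of $\chi$. So $g$ commutes with $K_n'$ on $V^{K_n,\chi}$. In particular $g$ preserves $E_n$, and the map $E_n\to V_f$ is equivariant.

The space $V^{K_n,\chi}$ is the direct sum of the $U_n$-eigenspaces for the characters that agree with $\theta$ on $U_n\cap K_n$. By \eqref{eq:R} there are $\delta$ such characters. The pairing $\psi\circ\omega_f$ between $\frac12\Gamma^+/\Gamma^+$ and $\frac12\Gamma^-/\Gamma^-$ is perfect, so $K_n'$ permutes these characters transitively. Each eigenspace is therefore isomorphic to $E_n$ as a representation of $\exp\Lambda$.
\end{proof}

\subsection{The character of each step}\label{subsec:trace}

Now take $V=\pi$. Put $D_n=f+R^e_{n,n}$. These compact sets increase to $S_f$, and $D_n\subset\Sigma_n$ for $n\geq a$.

\begin{proposition}\label{prop:trace}
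After shrinking $\Lambda$, for all large $n$ and all $Z\in\Lambda$,
\[
 \Tr(\exp Z\mid\pi_{f,n})=\int_{D_n}\psi(-B(s,Z))\,d\nu_f(s).
\]
\end{proposition}

\begin{proof}
We take $\Lambda\subset\Lambda_\pi$ and $\varpi^n\Gamma\subset\Lambda_\pi$. The implied constants below do not depend on $n$ or $Z$.

The trace of $\exp Z$ on $\pi^{K_n,\chi}$ is $\Tr(\pi(\exp Z)\epsilon_n)$. Conjugation by $\gamma_n^{-1}$ fixes $\exp Z$ and turns $\epsilon_n$ into the measure
\[
 \psi(\varpi^{-2n}B(f,Y'))\,dY'\qquad\text{on }\exp(\varpi^n\Gamma),
\]
where $dY'$ has total mass one. Write $\exp Z\exp Y'=\exp(Z+Y)$. Then $Y'$ is an analytic function of $(Z,Y)$. It vanishes for $Y=0$ and equals $Y$ for $Z=0$. Hence
\[
 Y'=\frac{1-e^{-\ad Z}}{\ad Z}\,Y+O(\|Z\|\,\|Y\|^2).
\]
For small $Z$, the map $Y\mapsto Y'$ is an isometry of $\varpi^n\Gamma$, so it preserves Haar measure. Since $[Z,f]=0$, we have $\varpi^{-2n}B(f,Y'-Y)=O(\|Z\|)$, and this lies in $\fo$ if $\Lambda$ is small enough. The translate of the measure by $\exp Z$ thus has Fourier transform
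\[
 \xi\longmapsto\psi(-B(\xi,Z))\,\one_{\varpi^{-2n}f+\varpi^{-n}R}(\xi).
\]
Applying \eqref{eq:LCE} and conjugating back by $\gamma_n$, we find
\begin{equation}\label{eq:traceK}
 \Tr(\exp Z\mid\pi^{K_n,\chi})=\int_{f+R_{n,n}}\psi(-B(\xi,Z))\,d\nu(\xi).
\end{equation}

By Lemma~\ref{lem:slice}, we can write $\xi=\Ad(\exp X)s$ with $X\in C_{n,n}$ and $s\in D_n$. We claim that $B(\xi-s,Z)\in\fo$. Put $X_1=\Ad(\gamma_n^{-1})X$ and $s_1=\Ad(\gamma_n^{-1})s$. Then $X_1=O(q^{-n})$ and $s_1=\varpi^{-2n}f+O(q^n)$. Since $B(f,[Z,X_1])=0$,
\[
 B(\xi-s,Z)=B\bigl(s_1,\,[Z,X_1]+O(q^{-2n}\|Z\|)\bigr)=O(\|Z\|).
\]
The claim follows after shrinking $\Lambda$ once more.

As $\vol(C_{n,n})=\delta$, Lemma~\ref{lem:slice} turns the right side of \eqref{eq:traceK} into $\delta$ times the integral in the statement. By Proposition~\ref{prop:filtration}, the left side is $\delta\,\Tr(\exp Z\mid\pi_{f,n})$.
\end{proof}

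\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:pos}, we can choose $k$ such that $\varpi^{-k}R$ is positive on $\g$. Put $\Lambda_M=\Lambda\cap\varpi^k\Gamma$, with $\Lambda$ as in Proposition~\ref{prop:trace}. Let $\Delta\subset\Lambda_M$ be uniform and let $\Omega$ be a $\Delta$-cell. Integrating Proposition~\ref{prop:trace} against $\epsilon_\Omega$ gives
\begin{equation}\label{eq:dim}
 \dim\pi_{f,n}[\Omega]=\nu_f(D_n\cap\Omega).
\end{equation}

Since $\gamma_n$ centralizes $\fm$, we have $\Delta\subset\varpi^k\Ad(\gamma_n)\Gamma$. Therefore $\Omega$ is stable under translation by $R_{n,k}$. For $n>k+d$, formula \eqref{eq:Re} shows that $R^e_{n,k}\subset R^e_{n-1,n-1}$. So for large $n$, both sets
\[
 D_n\cap\Omega\qquad\text{and}\qquad(D_n\smallsetminus D_{n-1})\cap\Omega
\]
are finite unions of cosets of $R^e_{n,k}$ contained in $\Sigma_n$. By \eqref{eq:product} and the choice of $k$, such a coset has positive $\nu_f$-measure if it meets $\XX$. Otherwise its measure is zero, because $\nu_f$ is supported on $\XX$. With \eqref{eq:dim}, we conclude that for large $n$,
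\[
\begin{aligned}
 \pi_{f,n}[\Omega]\neq0&\iff D_n\cap\Omega\cap\XX\neq\varnothing,\\
 \pi_{f,n}[\Omega]\neq\pi_{f,n-1}[\Omega]&\iff(D_n\smallsetminus D_{n-1})\cap\Omega\cap\XX\neq\varnothing .
\end{aligned}
\]
The spaces $\pi_{f,n}[\Omega]$ increase to $\pi_f[\Omega]$, and the sets $D_n$ increase to $S_f$. The first equivalence gives (1). The second shows that $\pi_f[\Omega]$ is finite-dimensional exactly when the closed set $\Omega\cap\XX$ lies in some $D_n$, that is, when it is compact. The formula in (2) is then \eqref{eq:dim} for large $n$.
\end{proof}

\begin{corollary}\label{cor:dim}
If $f\notin\WF(\pi)$, then $\pi_f=0$. If $Gf$ is a maximal orbit of $\WF(\pi)$, then $\dim\pi_f=c_{Gf}(\pi)$. Otherwise $\pi_f$ is infinite-dimensional.
\end{corollary}

\begin{proof}
Take $\Delta=0$. By the end of Section~\ref{sec:slice}, $\XX$ is empty in the first case and equals $\{f\}$ in the second. In the third case it contains a point $s\neq f$, and hence the unbounded sequence $\kappa^ns$.
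\end{proof}

\begin{remark}
The choices in Section~\ref{sec:pos} depend only on $P_0$ and on the set of orbits with nonzero coefficient, for which there are finitely many possibilities. Hence $\Lambda_M$ can be chosen to depend on $\pi$ only through the lattice $\Lambda_\pi$ on which \eqref{eq:LCE} holds.
\end{remark}

\section{Restriction to subgroups}\label{sec:restriction}

Let $H\subset M$ be as in the introduction, and write $r=r_H$. Fix a small uniform lattice $\Delta$ of $\fh$ inside $\Lambda_M$. Let $\Delta^*\subset\fh^*$ be the annihilator of $2\Delta$. The $\Delta$-cells are the inverse images under $r$ of compact open sets that partition $\fh^*$, so we regard cells and spectra as subsets of $\fh^*$.

The group $H$ preserves $\XX$. Since $B(f,\fm)=0$ and $\gamma$ centralizes $\fm$, we have $r(f)=0$ and $r\circ\kappa=\varpi^{-2}r$. Thus $r(\XX)$ is stable under $H$ and under multiplication by $\varpi^{\pm2}$. Theorem~\ref{thm:main}(1) now reads
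\begin{equation}\label{eq:spec}
 \Spec_\Delta(\pi_f)=r(\XX)+\Delta^* .
\end{equation}

\subsection{Admissibility}

\begin{proof}[Proof of Theorem~\ref{thm:adm}(1)]
By Lemma~\ref{lem:cells}(1) and Theorem~\ref{thm:main}(2), $\pi_f|_{\wt H}$ is admissible if and only if $r|_\XX$ is proper. If $s\in\XX\cap\fh^\perp$ and $s\neq f$, the unbounded sequence $\kappa^ns$ lies in the fibre over $0$. So $r|_\XX$ is not proper.

If there is no such $s$, then $\|r\|\geq\eta$ on the compact set $\XX\cap(\Sigma_0\smallsetminus\Sigma_{-1})$, for some $\eta>0$. Hence $\|r\|\geq\eta q^{2n}$ on $\XX\cap(\Sigma_n\smallsetminus\Sigma_{n-1})$, and $r|_\XX$ is proper.
\end{proof}

In the admissible case, let $\phi$ be a locally constant density on $\exp\Delta$. The image of $\pi_f(\phi)$ lies in $\pi_{f,n}$ for large $n$. Proposition~\ref{prop:trace} therefore gives
\begin{equation}\label{eq:push}
 \Tr\pi_f(\phi)=\int_{\fh^*}\widehat\phi\;d(r_*\nu_f).
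\end{equation}

\begin{remark}
Let $G=\GL_{2n}(F)$ with $n\geq2$, and let $f$ have Jordan type $(2^n)$. Then $M=\GL_n(F)$, and $\pi_f$ is the twisted Jacquet module along the radical of the parabolic of type $(n,n)$. The set $S_f\cap\fm^\perp$ consists of the block matrices $\left(\begin{smallmatrix}0&C\\1&0\end{smallmatrix}\right)$. Such a matrix is nilpotent exactly when $C$ is, and its Jordan blocks are then twice as long as those of $C$. So $\pi_f$ is an admissible representation of $\GL_n(F)$ if and only if $\WF(\pi)$ does not contain the orbit $(4,2^{n-2})$.
\end{remark}

\subsection{Finite length and the character expansion}\label{subsec:length}

From now on $H$ is connected reductive, with nilpotent cone $\mathcal N\subset\fh^*$. The preceding sections apply to the cover $\wt H$.

\begin{proof}[Proof of Theorem~\ref{thm:adm}(2)]
Suppose that $\pi_f|_{\wt H}$ is admissible of finite length. For small $\Delta$, apply \eqref{eq:spec} to $\pi$, and also to the representation $\pi_f|_{\wt H}$ with the zero triple. This gives
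\[
 r(\XX)+\Delta^*=\WF(\pi_f|_{\wt H})+\Delta^* .
\]
The set $r(\XX)$ is closed because $r|_\XX$ is proper. Multiplying by $\varpi^{2n}$ and letting $n\to\infty$, we obtain $r(\XX)=\WF(\pi_f|_{\wt H})\subset\mathcal N$.

Conversely, suppose that $\pi_f|_{\wt H}$ is admissible and that $r(\XX)\subset\mathcal N$. Let $\tau$ be a nonzero subquotient. Then $\Spec_\Delta(\tau)\subset\mathcal N+\Delta^*$. For $g\in H$, apply Lemma~\ref{lem:cells}(3) to $\Delta\cap\Ad(g)\Delta$, viewed inside $\Delta$ and inside $\Ad(g)\Delta$. It provides a lattice $P_g\subset\fh^*$, independent of $\tau$, such that
\[
 \Ad(g)\Spec_\Delta(\tau)\subset\Spec_\Delta(\tau)+P_g .
\]
Every $x\in\mathcal N$ is conjugate to $\varpi^2x$. By compactness of the unit sphere in $\mathcal N$, there is a finite set of elements $g\in H$ such that each $x\in\mathcal N$ satisfies $\|\Ad(g)x\|\leq q^{-1}\|x\|$ for one of them. So there is a constant $C$, independent of $\tau$, such that every $\xi\in\Spec_\Delta(\tau)$ gives rise to a point $\xi'\in\Spec_\Delta(\tau)$ with
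\[
 \|\xi'\|\leq\max(q^{-1}\|\xi\|,C).
\]
Iterating, we find that $\tau[\Omega]\neq0$ for one of the finitely many cells that meet the ball of radius $C$. The length of $\pi_f|_{\wt H}$ is therefore at most the sum of $\dim\pi_f[\Omega]$ over these cells, which is finite.

It remains to prove \eqref{eq:coeff}. Let $\OO\subset\WF(\pi)$ and $Y=\OO\cap S_f$. The measure $r_*\mu_{\OO,f}$ is $H$-invariant, finite on compact sets, and carried by the finitely many orbits in $\mathcal N$. Hence it equals $\sum_{\OO'}n_{\OO'}\mu_{\OO'}$ for some constants $n_{\OO'}$. The map $\kappa$ scales $\mu_{\OO,f}$ by $q^{\dim Y}$, while multiplication by $\varpi^{-2}$ scales $\mu_{\OO'}$ by $q^{\dim\OO'}$. Thus $n_{\OO'}=0$ unless
\[
 \dim\OO'=\dim Y=\dim\OO-\dim Gf .
\]
Assume this equality. The $H$-orbit of any $s\in Y\cap r^{-1}(\OO')$ has dimension at least $\dim\OO'$, so it is open in $Y$. The map $r:Hs\to\OO'$ is a local isomorphism. It preserves the symplectic forms, since $B(s,[Z,Z'])=r(s)([Z,Z'])$ for $Z,Z'\in\fh$. Therefore $n_{\OO'}$ is the number of points of $Y$ above a point of $\OO'$. Substituting in \eqref{eq:push} proves \eqref{eq:coeff}.
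\end{proof}

\subsection{Whittaker models of a restriction}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
Put $V=\pi_f|_{\wt H}$. In this proof, $\Gamma$, $R$, $K_n$ and $\chi$ denote the objects attached to $\wt H$ and $f'$. By Proposition~\ref{prop:filtration}, $V_{f'}\neq0$ if and only if $V^{K_n,\chi}\neq0$ for all large $n$.

The projector $\epsilon_n$ is conjugate to an idempotent on $\exp(\varpi^n\Gamma)$ whose Fourier transform is the indicator function of $\varpi^{-2n}f'+\varpi^{-n}R$. Let $n$ be so large that $\varpi^n\Gamma\subset2\Delta$, and hence $\Delta^*\subset\varpi^{-n}R$. By Lemma~\ref{lem:cells}(2) and \eqref{eq:spec}, $V^{K_n,\chi}\neq0$ if and only if this coset meets $r(\XX)$. Multiplying by $\varpi^{2n}$, the condition becomes
\[
 (f'+\varpi^nR)\cap r(\XX)\neq\varnothing .
\]
This proves that (1) and (3) are equivalent.

Exactness shows that (2) implies (1). Assume (1), and take a nonzero $v\in V^{K_n,\chi}$ with $n$ large. The subrepresentation generated by $v$ has an irreducible quotient $\tau$, in which $v$ has nonzero image. The bound on $n$ in Proposition~\ref{prop:filtration} does not depend on the representation, so $\tau_{f'}\neq0$.
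\end{proof}

\subsection{Arbitrary unipotent subgroups}

\begin{corollary}\label{cor:unip}
Let $U\subset G$ be the group of $F$-points of any unipotent subgroup, with Lie algebra $\fu$. Let $\chi_\xi(\exp Y)=\psi(-B(\xi,Y))$ be a character of $U$. Then every compact subgroup of $U$ has a nonzero $\chi_\xi$-eigenvector in $\pi$ if and only if
\[
 r_U(\xi)\in\overline{r_U(\WF(\pi))}.
\]
If $U$ is abelian, then $\overline{r_U(\WF(\pi))}$ is the closure of the set of $r_U(\xi)$ with $\pi_{U,\chi_\xi}\neq0$.
\end{corollary}

\begin{proof}
Take a uniform lattice $\Lambda_G\subset\g$ for which Theorem~\ref{thm:main} holds with $f=0$. The theorem then holds for all its conjugates. Choose a cocharacter $\lambda$ such that $\fu$ lies in the sum of its positive weight spaces, and put
\[
 \Delta_n=\fu\cap\Ad(\lambda(\varpi^{-n}))\Lambda_G .
\]
These are uniform lattices of $\fu$, and each compact subset of $\fu$ lies in $2\Delta_n$ for all large $n$.

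Since $\chi_\xi$ is a character of $U$, the set $\Omega_n=\xi+(2\Delta_n)^\perp$ is a $\Delta_n$-cell, and $\pi[\Omega_n]$ is the $\chi_\xi$-eigenspace of $\exp(2\Delta_n)$. By Theorem~\ref{thm:main}, it is nonzero exactly when $\Omega_n$ meets $\WF(\pi)$. The sets $r_U(\Omega_n)$ form a basis of neighborhoods of $r_U(\xi)$, and the first assertion follows.

For abelian $U$, the same eigenspace is nonzero exactly when $\pi_{U,\chi_\eta}\neq0$ for some $\eta\in\Omega_n$ \cite[Corollary~3.3]{Deng}. This gives the second assertion.
\end{proof}

\end{document}
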